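# Dynamic Binary Search Trees: Optimality up to a Factor of Nearly $\log^* n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dynamic binary search tree (BST) may restructure itself by rotations while it serves a sequence of queries. The dynamic optimality conjecture asserts that some online BST pays only a constant factor more than the best offline one ($OPT$). The best published competitive ratio on $n$ items is $O(\log\log n)$, first reached by Tango trees in 2004. In this paper we give a deterministic online BST whose competitive ratio is $O(\log^* n\cdot\log\log^* n)$. It is guided by a new lower bound on $OPT$. We keep the items at real positions, and after each query we replace the distance of every item from the queried one by its logarithm. Using conformal welding, we prove that the scales at which the queries are found add up to $O(OPT+n)$. We then show that a BST can follow these positions. Its search paths are optimal up to a constant factor, and the remaining factor is lost only in rotations.

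**Keywords:** Binary Search Trees, Dynamic Optimality Conjecture, Online Algorithms, Lower Bounds, Conformal Welding

## 1 Introduction

A binary search tree (BST) stores an ordered set and finds an item by walking down from the root. If the tree may not change, the best tree for a given sequence of queries depends only on their frequencies, and it can be computed in quadratic time [12].

Much less is known when the tree may be rotated between queries. Sleator and Tarjan [21] conjectured that their *Splay* tree is dynamically optimal, meaning that it pays at most a constant times the cost of the best algorithm that knows the sequence in advance. It is not known whether any online BST has this property. Tango trees [9] are $O(\log\log n)$-competitive, as are Multi-splay [24] and Chain-splay [10] trees. All three are analyzed through Wilber's first lower bound [26], which can be too small by a factor of $\log\log n$ [5, 13]. Wilber's second bound was recently shown to have the same defect [4].

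The other well-known candidate is *Greedy Future* [16, 17], which has an online geometric form [8]. Sadeh and Kaplan [20] showed that its competitive ratio is at least $2$, and Lewenstein [15] raised this to $9/4$. Sublogarithmic upper bounds for the two candidates appeared only in 2026. Chmel et al. [6] proved that Splay is $\tilde O(\log\log n)$-competitive. For Greedy, Guo et al. [11] proved $2^{O(\sqrt{\log\log n})}$ and Lewenstein [14] proved $O(\log\log n)$. If rotations are free, a constant ratio is achievable, as Blum, Chawla and Kalai [2] showed with an exponential-time algorithm.

**Our Contributions:**

1. We give a deterministic online BST, called *Flatten* ($FL$), whose competitive ratio is $O(\log^* n\cdot\lg\log^* n)$.
2. We prove a new lower bound on $OPT$. It is computed online by an explicit update of $O(n)$ real numbers, and it is tight up to the same factor.
3. The depths at which $FL$ finds its queries add up to $O(OPT+n)$. Thus searches are optimal up to a constant even when rotations are almost fully paid for.

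We do not settle the conjecture. As in [2], we charge for operations on the tree and not for deciding which ones to perform.

The proof views both $FL$ and $OPT$ as parametrizations of a circle. The distance between two parametrizations is a determinant known as the universal Liouville action [23], or the Loewner energy [25]. A rotation of $OPT$ changes it by $O(1)$. A step of $FL$ essentially never increases it, and on average decreases it in proportion to the scale of the query. Turning the positions into a tree is then cheap, except where the geometry spins for a long time. We bound the spinning by an area argument.

Several ingredients come from elsewhere. Hyperbolic geometry was applied to rotations by Sleator, Tarjan and Thurston [22]. We compare directly with the optimal tree, as in [6], and we use the sum-of-logarithms potential of [21]. Lemma 18 adapts the coin tossing of Cole and Vishkin [7], with randomized stopping of the kind used for private threshold selection [3].

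## 2 Model

We write $\lg$ and $\ln$ for the binary and natural logarithms. The items are $1,\dots,n$, the initial tree is $T_0$, and the queries are $X=[x_1,\dots,x_m]$.

**Definition 1 (Cost).** To serve $x_t$, an algorithm selects a subtree that contains the root and $x_t$, and rearranges it into any BST. It pays the number of selected nodes. We denote the total cost of $A$ by $cost(A,X,T_0)$, and the least possible total cost by $OPT$.

**Definition 2 (Competitiveness).** $A$ is $(\alpha,\beta)$-competitive if $cost(A,X,T_0)\le\alpha\cdot OPT+\beta$ for all $X$ and $T_0$.

A *schedule* is a sequence of rotations, performed anywhere in the tree, during which $x_1,\dots,x_m$ appear at the root in this order. The following equivalence is folklore, and we prove it in Appendix A.1.

**Lemma 3.** There is a schedule with $O(OPT)$ rotations. Conversely, an online schedule with $s$ rotations can be served online at cost at most $m+s$.

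**Definition 4 (Layout).** To lay out a BST on $[x-s,x+s]$, put its root at $x$ and lay out its subtrees on $[x-s,x-s/2]$ and $[x+s/2,x+s]$. The interval $(x-s/4,x+s/4)$ is the *core* of the root.

$FL$ keeps a tree $D$, positions $c_0<c_1<\dots<c_{n+1}$ in $[-1,1]$, and radii $r_1,\dots,r_n$. The indices $0$ and $n+1$ are sentinels. If the subtree of $v$ in $D$ consists of the items $i,\dots,j$, we put $I_v=[c_{i-1},c_{j+1}]$. Below, $\epsilon_1$ is a small absolute constant.

> **Algorithm 1: Flatten ($FL$)**
>
> *Start.* Rotate $D$ into a balanced tree and lay it out on $[-1,1]$. Let $c_i$ be the position of $i$ and $r_i$ half the length of its core. Put $c_0=-1$ and $c_{n+1}=1$, and run step 3. Start afresh after every $n^2$ queries.
>
> *Query $g$.* Let $c=c_g$ and $k=\ln(10^4/r_g)$.
>
> 1. The *crown* consists of the nodes $v$ with $|I_v|\ge\epsilon_1\cdot\mathrm{dist}(c,I_v)$. Rearrange it so that $g$ is the root and the crown nodes on each side form a perfectly balanced tree.
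> 2. For each $i\ne g$, including the sentinels, put $d=|c_i-c|$ and set
> $$c_i\leftarrow\mathrm{sign}(c_i-c)\Big(1+\frac{\ln(d/100)}{2k}\Big),\qquad r_i\leftarrow\frac{r_i}{2kd}.$$
> Then set $c_g\leftarrow0$ and $r_g\leftarrow1/4$.
> 3. While some node $x$ has a grandparent $z$ with $|I_x|>\frac34|I_z|$, do the following. If $x$ and its parent are children on the same side, rotate the parent above $z$. Otherwise rotate $x$ up twice.

## 3 Flattening and Competitive Bounds

Let $\tau(n)=\log^*n\cdot\lg\log^*n$, taken to be at least $1$. In this section we prove our main result.

**Theorem 5.** $FL$ is $\big(O(\tau(n)),\,O(n\lg n)\big)$-competitive.

Consider a run without restarts. Let $k_t$ be the value of $k$ at query $t$, and let $K=\sum_tk_t$. Theorem 5 follows from the next two theorems.

**Theorem 6.** $K=O(OPT+n)$.

**Theorem 7.** If $m\le n^2$, then $x_t$ has depth $O(k_t)$ in $D$ when it is queried, and $FL$ performs $O(\tau(n)\cdot K+n\lg n)$ rotations.

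*Proof of Theorem 5.* Apply Theorems 6 and 7 between consecutive restarts, and serve the resulting schedule by Lemma 3. Each additive term after the first is absorbed by the $n^2$ queries that precede it. ∎

Throughout, $\mathbb H$ is the upper half-plane and $\mathbb D$ is the unit disc. Distances, balls and areas in them are hyperbolic, except that kernels are integrated against Euclidean area $dA$. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. We use Koebe's theorems [19] freely.

### 3.1 The Distance Between Two Geometries

A *chart* is an orientation-preserving smooth diffeomorphism from a fixed circle $S$ onto $\partial\mathbb H$ or $\partial\mathbb D$. Given charts $p$ and $q$, glue the inside of $p$ to the outside of $q$ along $S$. The result is conformally a sphere. Let $F$ be the resulting conformal embedding of the inside of $p$. The *Grunsky kernel* is
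$$\Gamma(z,w)=\frac1\pi\left(\frac1{(z-w)^2}-\frac{F'(z)F'(w)}{(F(z)-F(w))^2}\right).$$
In the disc it equals $\frac1\pi\sum_{j,l\ge1}\sqrt{jl}\,\Gamma_{jl}z^{j-1}w^{l-1}$. We write $\Gamma(p,q)$ for both the matrix and the integral operator, which have the same singular values. Define
$$\Phi(p,q)=-\ln\det(1-\Gamma^*\Gamma),\qquad \mu(E)=\iint_E|\Gamma(z,w)|^2\,dA(z)\,dA(w).$$

We need the following standard facts about the period map into the Siegel disc [1, 18, 23].

**Lemma 8.** $\Gamma(p,q)$ is symmetric and of trace class, and has norm less than $1$. The quantity $\Phi(p,q)\ge\|\Gamma\|_2^2$ is symmetric in $p,q$, and is unchanged by applying a Möbius map to either chart. For charts $p,q,q'$ and $T=\Gamma(q,q')$,
$$\Phi(q,q')=\Phi(p,q)+\Phi(p,q')+2\ln\big|\det\big(1-\Gamma(p,q)^*\Gamma(p,q')\big)\big|,\tag{1}$$
$$\|\Gamma(p,q)-\Gamma(p,q')\|_1\le\|T\|_1/(1-\|T\|).\tag{2}$$

Indeed, the functions on $S$ that extend holomorphically to the outside of $q$ form the graph of $\Gamma(p,q)$ in the Fourier basis of $p$. Identity (1) says that the normalized Gram determinant of two such subspaces does not depend on the basis. If the change of basis from $q$ to $p$ has blocks $A,B$, then the difference in (2) is $(A^{\mathsf T})^{-1}T(1+A^{-1}BT)^{-1}A^{-1}$, where $A^{-1}$ and $A^{-1}B$ are contractions.

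An *elementary move* composes a chart with a Möbius map, or with a member of a fixed $C^\infty$-compact set of diffeomorphisms. By (1), an elementary move of either chart changes $\Phi$ by $O(1)$. By (2), an elementary move of $q$ changes $\Gamma(p,q)$ by $O(1)$ in trace norm.

**Lemma 9.**

(a) If $F$ extends univalently to the Euclidean disc of radius $r$ about $z$, then $\int|\Gamma(z,w)|^2dA(w)=O(r^{-2})$. In particular, $\mu(E\times\mathbb H)=O(\mathrm{area}(E))$.

(b) Let $U$ be a disjoint union of simply connected hyperbolic surfaces, and let $V\subset U$ be enclosed by curves of total hyperbolic length $\ell$ in $U$. For a conformal embedding $F$ of $U$ in the sphere, let $W_F(z,w)=F'(z)F'(w)/\pi(F(z)-F(w))^2$. Restricted to $V\times V$, the difference of two such kernels has trace norm $O(\ell)$. So does the part of $W_F$ that joins two different components.

*Proof.* (a) For $|w-z|<r/2$, Koebe's theorem gives $|\Gamma|=O(r^{-2})$. For the other $w$, integrate the two terms separately, substituting $\zeta=F(w)$ in the second.

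(b) $W_F$ is a compression of the Beurling transform, so its norm is at most $1$. Both kernels in the statement are holomorphic on $U\times U$, so they factor on each side through the Bergman projection $P$ of $U$. Finally, $\|1_VP\|_2^2=\mathrm{area}(V)/4\pi\le\ell/4\pi$ by the hyperbolic isoperimetric inequality. ∎

### 3.2 The Effect of a Single Query

Fix a schedule that starts from the balanced tree and has $O(OPT+n)$ rotations. Regard the items and the sentinels as fixed points of $S$. We maintain a chart $p$ that sends them to the positions of $FL$, and a chart $q$ that sends the items to the layout of the schedule's tree on $[-1,1]$. Initially $p=q$. The map $\psi=p\circ q^{-1}$ will satisfy two invariants.

* **(I1)** $\psi(x)=x$ for $|x|\ge4$.
* **(I2)** On the core of item $i$, $\psi$ is a composition of affine maps and logarithms, so it extends to a univalent self-map of $\mathbb H$. Its derivative at the center, times half the length of the core, is $r_i$.

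By (I2) and Koebe's theorem, the image of the core of $i$ contains $(c_i-r_i/2,\,c_i+r_i/2)$. Hence no other position lies in this interval.

*A rotation of the schedule.* Suppose that it occurs in the subtree laid out on $[x-s,x+s]$. Compose $q$ with a diffeomorphism that is supported in $[x-\frac32s,x+\frac32s]$ and is affine on the two cores and the three subtree intervals involved. One fixed diffeomorphism and its inverse suffice, up to affine conjugation. This takes $O(1)$ elementary moves and preserves the invariants.

*A query to $g$.* Now $g$ is at the root of the schedule's tree, so its core is $(-\frac14,\frac14)$. Put $\rho=r_g/100$, so that $k=\ln(100/\rho)$. Define the univalent self-maps of $\mathbb H$
$$f^\pm(z)=\pm\Big(1+\frac1{2k}\ln\frac{\pm(z-c)}{100}\Big).$$
The *cut* $\gamma$ is the vertical segment from $c+i\rho$ to $c+100i$. Its length is $k$.

We pass from $p$ to the new chart through an intermediate one. The integral
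$$u(z)=\int_c^z\frac{100\,d\zeta}{\sqrt{(\rho^2+(\zeta-c)^2)(100^2+(\zeta-c)^2)}}$$
maps $\mathbb H\setminus\gamma$ conformally onto a cylinder of circumference $s=2k+O(1)$ and height $\pi/2+o(1)$. Thus $\exp(2\pi iu/s)$ maps it onto an annulus $\sqrt\lambda<|w|<1$, where $\lambda=e^{-(\pi^2+o(1))/k}$. Its boundary values, composed with $p$, define a chart $e$.

The two sides of $\gamma$ go to conjugate points of the inner circle. Hence the welding map of $(e,p)$ is $1/w+\lambda w$, and
$$\Gamma(e,p)=\Lambda:=\mathrm{diag}(\lambda,\lambda^2,\lambda^3,\dots).$$

**Lemma 10.** There is a diffeomorphism $f$ that equals $f^\pm$ for $\rho\le\pm(x-c)\le100$, maps $[c-\rho/2,c+\rho/2]$ affinely onto $[-\frac14,\frac14]$, and equals $(x-c)/50$ for $|x-c|\ge200$, such that $f\circ p$ is obtained from $e$ by $O(\ln^2k)$ elementary moves.

The proof is in Appendix A.2. The new chart is $p'=f\circ p$, which agrees with step 2 of the algorithm.

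We then restore the invariants. By (I2), $f\circ\psi$ maps an interval of length $\Omega(1)$ around $0$ onto $[-\frac14,\frac14]$, with uniformly bounded derivatives. By (I1), the same holds near $\infty$. So $O(1)$ elementary moves of $q$, supported in $(-\frac12,\frac12)$ and outside $[-1,1]$, make $q=p'$ on the core of $g$ and on $|x|\ge4$.

Let $V^\pm=\{z\in\mathbb H:\ 2\rho\le|z-c|\le50,\ |\arg(\pm(z-c))|\le\pi/4\}$, and $V=V^+\cup V^-$. The maps above identify $V$ conformally with a subset of the inside of each of $p$, $e$ and $p'$.

**Lemma 11.**

(a) Restricted to $V\times V$, the operators $\Gamma(p,q)$, $\Gamma(e,q)$ and $\Gamma(p',q)$ differ by $O(k)$ in trace norm.

(b) For $(p,q)$, both $\mu((\mathbb H\setminus V)\times\mathbb H)$ and $\mu(V^+\times V^-)$ are $O(k)$.

(c) For $(e,q)$, the $\mu$-mass between the upper and the lower half-disc is $O(\ln k)$.

*Proof.* Let $U^\pm$ be the quarter-annulus $\{\rho<|z-c|<100,\ \pm\mathrm{Re}(z-c)>0\}$ in $\mathbb H$, glued along its real side to the lower half-disc on the corresponding interval of $q$. The surface $U^+\sqcup U^-$ embeds in all three welded spheres.

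The boundary of $V^\pm$ meets the real line at $c\pm2\rho$ and $c\pm50$. By the invariants, the gluing is analytic near these points, with bounded distortion at the scales $\rho$ and $1$ respectively. So the boundary of $V^\pm$ closes up, through a semicircle on the side of $q$, to a curve of length $O(k)$ in $U^\pm$.

Apply Lemma 9(b) to the welding maps. Apply it also to the coordinate maps of the three charts, on the quarter-annuli doubled by reflection. This gives (a) and the second bound in (b). The complement of $V$ consists of a set of area $O(k)$ and the regions $|z-c|<2\rho$ and $|z-c|>50$. Across the latter two, $F$ extends univalently. Lemma 9(a) gives the first bound in (b).

For (c), the real diameter of $\mathbb D$, continued by the imaginary axis on the side of $q$, cuts the welded sphere in two. The map $F$ extends univalently to Euclidean discs of radius $\Theta(1/k)$ about $\pm1$. By Lemma 9(a), the points in the inner halves of these discs, together with the other points within distance $1$ of the diameter, carry mass $O(\ln k)$. The rest of each half-disc is enclosed on its side by a curve of length $O(\ln k)$, so Lemma 9(b) applies. ∎

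For $\Gamma=\Gamma(e,q)$, define the *gain* of the query to be
$$G=\sum_j\lambda^{2j}\Big(1-\sum_l|\Gamma_{jl}|^2\Big)+\frac12\sum_{j,l}|\Gamma_{jl}|^2(\lambda^j-\lambda^l)^2\ \ge0 .$$

**Lemma 12.** A query decreases $\Phi$ by at least $G-o(k)-O(1)$.

*Proof.* By Lemma 10 it suffices to compare $\Phi(p,q)$ with $\Phi(e,q)$. Use (1) with reference chart $e$, and expand the logarithms:
$$\Phi(p,q)-\Phi(e,q)=\sum_{j\ge1}\frac{\mathrm{tr}\,\Lambda^{2j}-\mathrm{Re\,tr}(\Lambda\Gamma)^{2j}}j-\sum_{j\text{ odd}}\frac2j\,\mathrm{Re\,tr}(\Lambda\Gamma)^j .$$
Since $\|\Gamma\|\le1$, every term of the first sum is nonnegative by Hölder's inequality. Since $\Gamma$ is symmetric, the first term is at least $\sum_j\lambda^{2j}-\sum_{j,l}\lambda^{j+l}|\Gamma_{jl}|^2=G$.

It remains to bound the second sum. View the operators on $L^2(\mathbb D)$, and let $\sigma$ be multiplication by $1$ on the upper half-disc and by $-1$ on the lower one. Lemma 11(c) gives $\|\sigma\Gamma\sigma-\Gamma\|_2^2=O(\ln k)$.

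The kernel of $\Lambda$ is $\int_{|\zeta|<\sqrt\lambda}B(z,\zeta)B(w,\bar\zeta)\,dA(\zeta)$, where $B$ is the Bergman kernel. This is an integral of rank-one operators over a disc of area $O(k)$, and only $O(\ln k)$ of this area lies within any fixed distance of the diameter. Far from the diameter, $B(\cdot,\zeta)$ and $B(\cdot,\bar\zeta)$ have almost all of their norms in opposite half-discs. Hence $\|\sigma\Lambda\sigma+\Lambda\|_1=o(k)$.

Since $\|\Lambda\|_2=O(\sqrt k)$, we get $\|\sigma\Lambda\Gamma\sigma+\Lambda\Gamma\|_1=o(k)$. For odd $j$ this implies $|\mathrm{tr}(\Lambda\Gamma)^j|\le j\cdot o(k)$. Also $|\mathrm{tr}(\Lambda\Gamma)^j|\le\mathrm{tr}\,\Lambda^j=O(k/j)$. Together, these bounds show that the second sum is $o(k)$. ∎

### 3.3 Lower Bound for *OPT*

If every query had gain $\Omega(k)$, Theorem 6 would follow at once. This may fail when the optimal tree folds each side of the cut onto itself. We show that a query with small gain leaves behind a band that is strongly correlated with itself, and that later queries rarely destroy these correlations.

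In the disc of $e$, put $y(w)=k(1-|w|^2)$. For a small constant $\delta$, let $Z=\{\delta\le y\le2\delta\}$.

**Lemma 13.** For all $\delta$ and $M$ there are $\epsilon$ and $k_0$ such that the following hold for $(e,q)$ whenever $k\ge k_0$ and $G\le\epsilon k$:
$$\mu(Z\times Z)\ge\frac k{12\delta}-k,\qquad\mu(Z\times\{y<\delta^2\})\le2k,$$
$$\mu\{(z,w):z\in Z,\ |\arg z-\arg w|\le M/k\}\le k.$$

*Proof.* Fix a large $A$ and a small $\eta$. As $\epsilon\to0$, the definition of $G$ shows that both
$$\sum_{j\le Ak}\Big(1-\sum_l|\Gamma_{jl}|^2\Big)\qquad\text{and}\qquad\sum_{j\le Ak}\ \sum_{|l-j|>\eta k}|\Gamma_{jl}|^2$$
become arbitrarily small fractions of $k$.

For rotation-invariant sets $E,E'$ we have $\mu(E\times E')=\sum|\Gamma_{jl}|^2b_jb'_l$. The set $\{a\le y\le a'\}$ has weights $b_j=(1-a/k)^j-(1-a'/k)^j$. Hence, up to an arbitrarily small fraction of $k$, the first two masses are
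$$k\int_0^\infty(e^{-\delta x}-e^{-2\delta x})^2dx=\frac k{12\delta},\qquad k\int_0^\infty(e^{-\delta x}-e^{-2\delta x})(1-e^{-\delta^2x})\,dx\le\frac{3k}4 .$$

For the third mass, the entries with $|j-l|>\eta k$ are negligible. Consider the other entries, fix $|z|$ and $|w|$, and apply Parseval's identity to the common rotation of $z$ and $w$. For each value of $j+l$ we are left with a trigonometric polynomial in $\arg z-\arg w$ that has at most $\eta k+1$ terms. An arc of length $2M/k$ carries at most an $O(\eta M+M/k)$ fraction of its squared norm. The total mass is $O(k/\delta)$, so a small $\eta$ and a large $k_0$ suffice. ∎

Call a query as in Lemma 13 *folded*. We maintain a family of disjoint subsets of $\mathbb H$, called *pieces*, which is initially empty. At each query we do the following.

1. Replace every piece by its intersections with $V^+$ and with $V^-$.
2. If the query is folded, remove $Z$ from all pieces, and create the new piece $Z\cap V$.
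3. Map $V^\pm$ by $f^\pm$.

On $V$, the function $y$ is comparable to the angle between $z-c$ and the real axis. So a new piece is placed over $[-1,1]$ at height $\Theta(\delta/k)$. For the same reason, the points of $V$ with $y\ge\delta^2$ lie within a distance $d_0=d_0(\delta)$ of the line $\mathrm{Re}\,z=c$. The *extent* of a piece at a query is the diameter of its part within distance $d_0$ of this line.

**Lemma 14.** Let a piece be created by query $s$, and let $L_0$ be large in terms of $\delta$. Over all later queries and all descendants of this piece, the extents that exceed $L_0$ add up to $O(k_s/L_0)$.

The proof, in Appendix A.2, uses the fact that a query shortens the part of a piece that runs along its cut.

**Theorem 6 (restated).** $K=O(OPT+n)$.

*Proof.* Let $B=OPT+n\ge m$. There are $O(B)$ elementary moves of $q$. Define
$$\Psi=\sum_{\text{pieces }P}\mu(P\times P)\ \le\ \Phi .$$
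This is the squared Hilbert–Schmidt norm of a block-diagonal part of the contraction $\Gamma$. So a change of $\Gamma$ by $x$ in trace norm changes $\Psi$ by at most $2x$.

Each move of $q$ therefore changes $\Psi$ by $O(1)$. By Lemma 11, steps 1 and 3 and the changes of chart decrease $\Psi$ by at most $Ck$, for an absolute constant $C$. We evaluate step 2 in the chart $e$.

The set $Z\setminus V$ has area $O(1/\delta)$. So for large $k_0$, the new piece contributes at least $k/12\delta-O(k)$. The loss is at most twice the mass of the pairs $(z,w)$ that lie in a common old piece and have $z\in Z$.

By Lemma 13, the pairs with $y(w)<\delta^2$, and the pairs whose arguments differ by at most $M/k$, have mass at most $3k$. Any other pair shows that its piece has extent $\Omega(M)$. The part of $Z$ in a piece of extent $L\ge1$ has area $O_\delta(L)$, and Lemma 9(a) bounds its mass by the same amount. By Lemma 14, if $M$ is large in terms of $\delta$, these last losses add up to at most $K$ over the whole run.

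Increasing $C$, we obtain
$$\frac1{12\delta}\sum_{\text{folded}}k_t\ \le\ \Phi_{\rm end}+CK+O(B).$$
Choose $\delta$ so that $1/12\delta\ge10(C+1)$. Then choose $M$, and then $\epsilon$ and $k_0$. The folded queries contribute at most $K/10+\Phi_{\rm end}/10+O(B)$ to $K$.

Initially $\Phi=0$. Summing Lemma 12 over the run gives
$$\Phi_{\rm end}+\sum_tG_t\le\frac\epsilon{10}K+O(B).$$
A query that is not folded has $k_t<k_0$ or $G_t>\epsilon k_t$, so these queries contribute at most $K/10+O(B)$. Altogether $K\le0.21K+O(B)$. ∎

### 3.4 Trajectories and Turning

A query bends even those subtrees that are far from its cut. To first order, the bending is a hyperbolic rotation. In this subsection we bound how much of it can accumulate.

At query $t$, the map $f_t=f^\pm$ is injective on the two halves of the annulus $\rho<|z-c|<100$. A *trajectory* is a maximal sequence of points with $z_{t+1}=f_t(z_t)$. At query $t$ it *turns* by $\varphi=\arg f_t'(z_t)$ and *ages* by $a_t(z_t)=e^{-2\,\mathrm{dist}(z_t,\gamma_t)}$. We have $\varphi^2=O(a_t)$, and the integral of $a_t$ over $\mathbb H$ is $O(k_t)$. Let $\theta$ denote the accumulated turn.

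Fix a small constant $\eta$, and a constant $\epsilon$ that is small in terms of all the other constants of this subsection. Cut each trajectory greedily into *stretches* of total age at most $\epsilon$. If a query would push the age above $\epsilon$, it is an *aging end* and belongs to no stretch.

We measure a set of events on stretches by the area of the corresponding points, summed over time. Area is preserved along a stretch up to a factor of $1+O(\epsilon)$. So the aging ends have measure $O(K/\epsilon)=O(K)$.

**Lemma 15 (Rigidity).** Fix $M$, and suppose that $z$ ages by at most $2\epsilon$ during a time interval.

(a) On the ball $B(z,M)$, the composition of the logarithms applied to $z$ is within $O_M(\epsilon)$ of the rotation by $\theta$ about $z$, in the normalized coordinate $(w-\mathrm{Re}\,z)/\mathrm{Im}\,z$. If $|\theta|$ stays small, the same holds on the Euclidean disc of radius $3$ in this coordinate.

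(b) If the angle of $z$ has previously ranged over an interval of length $\eta/100$, then the ball stays inside one half of the annulus at every query. So its points follow these same maps.

*Proof.* (a) In the normalized coordinate, one step is $w\mapsto w+\frac\varphi2(1+w^2)+O(\varphi^2)$ on bounded sets. Up to $O(\varphi^2)$, this is the rotation by $\varphi$ about $i$. These rotations are isometries of the spherical metric, so the errors add up to $O(\epsilon)$.

(b) The point $z$ is far from the cut. So if the claim fails, then either $|z-c|>50$, or $|z-c|<2\rho$ and $\mathrm{Im}\,z/\rho$ is tiny. In the first case $z$ is not in the image of the previous query, so it has no past.

In the second case, (I2) and Koebe's theorem trace $z$ back to the previous query to $g$, or to the start. There it was a point over the core of $g$, at a tiny relative height. Its trajectory began at that point, and by Koebe's theorem it has turned by a tiny amount since. Both cases contradict the assumption. ∎

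By (a) and Cauchy's estimates, a point $w$ of the ball turns by $\int_0^\theta P_w(x)\,dx+O_M(\epsilon)$, where $P_w$ is the Poisson kernel of $w$ as seen from $z$. In particular, the turn of $w$ is an increasing function of $\theta$, up to $O_M(\epsilon)$.

**Definition 16 (Peaks and runs).** A time $t$ is a *peak* of a stretch if it is the first maximum of $\theta$ on an interval $[s,s']$ of the stretch, where $\theta(s)\le\theta(t)-\eta$, and either $\theta(s')\le\theta(t)-\eta$ or $s'=m$. The symmetric minima are peaks too. A *run* is a maximal interval of a stretch that has no peak in its interior and on which $\theta$ ranges over at least $\eta$. Its *length* is this range.

A run is increasing or decreasing up to an error of $\eta$. By Lemma 15(b), it ends at a peak or at an aging end.

**Lemma 17.** The peaks have measure $O(K)$.

*Proof.* Let $P$ be their measure. It is finite, since a stretch with a peak turns by at least $\eta/m$ at some query. Consider a peak $t$ of $z$, say a maximum, and its minimal interval $[s,s']$. Each time lies in $O(1)$ such intervals of the same stretch. Let $s_1$ be the last time before $t$ at which $\theta\le\theta(t)-0.9\eta$. Lemma 15 applies on $[s_1,s']$.

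As $z$ turns, the upward direction at $z$ sweeps across the surrounding points. Take the points $w$ at distance between $M$ and $M+1$ from $z$, in the directions swept while $\theta-\theta(t)\in[-2\eta/3,-\eta/3]$. They have area $\Omega(\eta e^M)$.

For large $M$, each such $w$ turns by nearly $2\pi$ while its direction is swept. So unless $w$ has an aging end in $[s_1,s']$, it has a peak $t_w$ there. Moreover, $\theta_w(t_w)=\theta_w(t)+O_M(\epsilon)$.

At time $t$, the point $z$ is seen from $w$ within an angle $O(e^{-M}/\eta)$ of the upward direction. The same therefore holds at time $t_w$. So the points $z$ that lead to a given peak of $w$ have area $O(1/\eta)$. Counting the pairs $(z,w)$ in two ways gives
$$\Omega(\eta e^M)\cdot P\le O(1/\eta)\cdot P+O_M(K).$$
A large constant $M$ completes the proof. ∎

The proof used the fact that nearby points agree on the time of a peak. A long run has no such distinguished moment, so we manufacture one. The next lemma is the only source of the factor $\tau(n)$. It is proved in Appendix A.2.

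**Lemma 18.** For each $\delta>0$ there are $R=O_\delta(\tau(m))$ and a randomized rule with the following properties. The input is a real $u$ and a nondecreasing function $\vartheta$ on an interval of times in $[0,m]$, whose increments are at most $1$ and whose range spans $[u-R,u+R]$. The output is a real *marker*.

The marker depends only on the times with $|\vartheta-u|\le R$, and it shifts with $\vartheta$ and $u$. If two inputs differ by at most $10$ in $u$ and in these values of $\vartheta$, then with probability $1-\delta$ their markers differ by at most $100$, and are equal if the two functions are equal.

**Lemma 19.** The total length $\mathcal V$ of the runs, integrated over all stretches, is $O(\tau(m)\cdot K)$.

*Proof.* By symmetry we consider increasing runs. In such a run, let $\vartheta$ be the running maximum of $\theta$, and let $\omega_t$ be its increment at query $t$. Elsewhere let $\omega_t=0$.

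Call a point *central* at time $t$ if $\vartheta(t)$ is more than $R$ from both ends of its run. For a central point $z$, let $\xi(z)$ be the marker of $(\vartheta,\vartheta(t))$ minus $\theta(t)$. We use the same random choices for all points.

For two points at distance at most $2$, let $\beta(z,w)=\pm\int dx/y$ along the geodesic from $z$ to $w$. This is the angle between the upward direction and its parallel transport. We choose the sign so that $\theta_w-\theta_z-\beta(z,w)$ is invariant under rigid rotations. Then $|\beta|\le2$, and the sum of $\beta$ around a triangle is its signed area $A$, for the appropriate orientation.

Put $\alpha(z,w)=\xi(w)-\xi(z)+\beta(z,w)$. Let $\bar\alpha$ be the expectation of $\alpha$ truncated to $[-200,200]$, and let $\bar\alpha=0$ if one of the points is not central.

Consider a triple $z,w,v$ of diameter at most $2$. Call a time *safe* if $z$ is at least $3R$ from the ends of an increasing run, and neither $w$ nor $v$ has a peak or an aging end while $\vartheta_z$ is within $2R$ of its present value. By Lemma 17, the unsafe times have total $\omega$-weight $O(RK)$.

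At a safe time all three points are central. By Lemma 15, their functions $\vartheta$ differ by constants up to an error of $10$. So Lemma 18 gives two facts.

* (i) $\bar\alpha(z,w)+\bar\alpha(w,v)+\bar\alpha(v,z)=A(z,w,v)+O(\delta)$.
* (ii) While $\vartheta_z$ advances by $N$, each of these three terms changes by $O(N\delta+\epsilon)$.

Let $\kappa(z,w,v)$ be $A(z,w,v)$ times a smooth, nonnegative, symmetric function of the three distances, supported on diameters at most $1$. Reflection in the geodesic through two of the points shows that the integral of $\kappa$ over the third point is zero. Consider
$$J=\sum_t\iiint\omega_t(z)\,\kappa(z,w,v)\,\big(\bar\alpha(z,w)+\bar\alpha(w,v)+\bar\alpha(v,z)\big).$$
By (i), $J\ge(c_1-O(\delta))\mathcal V-O(RK)$ for an absolute constant $c_1>0$.

On the other hand, the first and third terms integrate to zero. The second would also integrate to zero if we replaced $\omega_t(z)$ by $\omega_t(w)$. To bound the effect of this replacement, divide the safe times of each triple into blocks in which $\vartheta_z$ advances by about $N$. Over a block, the sums of $\omega_t(z)$ and of $\omega_t(w)$ differ by $O(1)$. The remaining factors, including the area elements, vary by $O(N\delta+\epsilon)$, by (ii) and Lemma 15. Hence
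$$|J|\le O(1/N+N\delta+\epsilon)\,\mathcal V+O(RK).$$
Choosing $N$ large, and then $\delta$ and $\epsilon$ small, gives $\mathcal V=O(RK)$. ∎

### 3.5 Upper Bound for *FL*

The position $c_v$ divides $I_v$ into two parts $I_v^-$ and $I_v^+$. Let
$$\pi_v=\ln\frac{|I_v|}{|I_v^-|}+\ln\frac{|I_v|}{|I_v^+|}\ \ge0 .$$
For fixed positions, $\sum_v\pi_v$ equals $\sum_v\ln|I_v|$ plus a term that does not depend on the tree.

So a repair in step 3 decreases $\sum_v\pi_v$ by at least $\ln\frac94>0.8$. Indeed, a single rotation replaces an interval longer than $\frac34|I_z|$ by one shorter than $\frac14|I_z|$. A double rotation replaces two intervals longer than $\frac34|I_z|$ by two of total length $|I_z|$. A repair changes $\pi_v$ for at most three nodes.

After step 3, interval lengths shrink by a factor of $\frac34$ every two levels. This gives the following *packing property*: only $O(1)$ nodes have intervals of length $\Theta(s)$ within distance $O(s)$ of a given position.

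**Lemma 20.** The crown contains the search path and has $O(k)$ nodes. Steps 1 and 2 increase the sum of $\pi_v$ over the crown by $O(k)$.

*Proof.* The crown is closed under taking parents, and it contains every node whose interval touches $c$. Its intervals have lengths between $\epsilon_1r_g/2$ and $2$. By the packing property it has $O(1)$ nodes per scale, and $O(k)$ in total.

Consider one side of $g$, with $N$ crown nodes. They divide this side into intervals $P_0,\dots,P_N$, where $P_0$ touches $c$. For $i\ge1$, let $s_i$ be the logarithm of the ratio between the distances from $c$ to the two ends of $P_i$.

Each $P_i$ is one of the two parts of a crown node $v$, and $|I_v|=\Omega(\mathrm{dist}(c,P_i))$. So before the query, these parts contribute at least $\sum_i\max(0,\ln(1/s_i))-O(N)$.

After the query, $|P_0|\ge\frac12$ and $|P_i|=s_i/2k$. The nodes on one level of the balanced tree have disjoint intervals. By concavity, the sum of $\ln|I_v|$ over this tree is at most $-N\ln N+O(N)$. So the new sum of $\pi_v$ is at most
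$$\sum_{i\ge1}\ln(1/s_i)+N\ln(2k/N)+O(N+1).$$
The last two terms are $O(k)$, and the new term of $g$ is $O(1)$. ∎

**Theorem 7 (restated).** If $m\le n^2$, then $x_t$ has depth $O(k_t)$ in $D$ when it is queried, and $FL$ performs $O(\tau(n)\cdot K+n\lg n)$ rotations.

*Proof.* Lemma 20 bounds the depths, and shows that step 1 uses $O(K)$ rotations in total. It remains to count the repairs.

For the analysis, each node $v$ keeps a *record* of $\pi_v$ and a tracked point $z_v$. To *reset* $v$, we set the record to $\pi_v$ and put $z_v$ at Euclidean height $|I_v|$ above the midpoint of $I_v$. We reset all nodes at the start, the crown nodes after step 2, and the nodes changed by a repair. We also reset $v$ when $z_v$ has aged by $\epsilon$ or turned by $10\eta$ since its last reset. We call this last kind of reset a *refresh*.

Take $\epsilon_1$ small in terms of $\epsilon$. A node outside the crown has $|I_v|<\epsilon_1\cdot\mathrm{dist}(c,I_v)$. So its tracked point ages and turns by less than $\epsilon$ in one query, and the unit ball around it lies in one half of the annulus.

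By Lemma 15(a), the map applied to $I_v$ since the last reset is within $O(\eta+\epsilon)$ of an affine map on a complex neighborhood of $I_v$. So for small $\eta$, every record is within $0.1$ of the true value. Also, $z_v$ stays within distance $1$ of the place where a reset would put it.

The sum of the records is nonnegative, and is initially $O(n\lg n)$. A repair decreases it by at least $0.5$. A refresh increases it by at most $0.1$, and the crown increases it by $O(k)$. So it suffices to show that there are $O(\tau(n)K)$ refreshes.

Charge each refresh to the points of the unit ball around $z_v$, during the period since the last reset. By the packing property, a point is charged by $O(1)$ periods at any one time.

If the period ends by aging, each of these points ages by $\Omega(\epsilon)$. So there are $O(K)$ such periods.

If the period ends by turning, each of these points turns by at least $3\eta$, since its Poisson kernel is at least $1/e$. So during the period it has an aging end, or has a peak, or advances a run by at least $\eta$. By Lemmas 17 and 19 there are $O(\tau(m)K)$ such periods. Finally, $\tau(m)=O(\tau(n))$. ∎

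## 4 Conclusions and Open Questions

We gave an online BST whose competitive ratio is $O(\log^*n\cdot\lg\log^*n)$. We also gave a lower bound $K$ that determines $OPT$ within this factor, up to an additive term. The argument does not use Wilber's bounds, and the comparison between $K$ and $OPT$ in Theorem 6 loses only a constant.

The dynamic optimality conjecture remains open. Our analysis loses more than a constant in only one place, namely the total length $\mathcal V$ of the runs. The proof of Theorem 7 bounds the number of rotations by $O(K+\mathcal V+n\lg n)$. So if $\mathcal V=O(OPT+n)$, then $FL$ is dynamically optimal.

Two further questions are natural. First, $FL$ updates all positions after every query, and we do not know how to run it in time proportional to its cost. Second, Greedy Future also flattens the two sides of the search path, and step 2 may be seen as a continuous version of it. It would be interesting to bound Greedy Future or Splay directly in terms of $K$.

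## A Appendix: Deferred Proofs and Discussions

### A.1 Executing Rotations Lazily

*Proof of Lemma 3.* Any two BSTs on $s$ nodes differ by at most $2s$ rotations. So each step of $OPT$ can be performed by first bringing $x_t$ to the root and then forming the required tree.

For the converse, describe a node by a triple: its item, and the two items or sentinels just outside its subtree. A rotation consumes two triples and creates two. Say that it *depends* on the rotations that created the triples it consumes. Any set of rotations that is closed under dependence can be executed in its original order, because the two triples of each rotation are then present and form a parent and a child.

When the schedule has $x_t$ at the root, we execute the rotation that created this root triple, together with everything on which it depends, omitting what we have already executed. Each rotation of the batch, except the last, shares an item with a later one. The last involves the root. By backward induction, the items of the batch form a subtree that contains the root and $x_t$. Its size is at most one plus the number of rotations in the batch. ∎

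### A.2 Omitted Proofs

*Proof of Lemma 10.* Let $h=e\circ(f\circ p)^{-1}$, written in angle coordinates. On the two arcs where $f=f^\pm$, the formula for $u$ shows that $\ln h'$ is a smooth bounded function plus terms that decay exponentially in $kd$. Here $d$ is the distance to the nearest endpoint of these two arcs. On the two arcs where $f$ is affine, $h'=\Theta(1/k)$ and $\ln h'$ has bounded derivatives.

On each of the four remaining arcs we are free to choose $h$. It must map an arc of length $\Theta(1)$ onto one of length $\Theta(1/k)$. Choose it smoothly, with $h'=\Theta(1/k+(1+kd)^{-2})$, so that the $j$-th derivative of $\ln h'$ is $O_j((d+1/k)^{-j})$ everywhere.

By a dyadic partition, $\ln h'$ is a constant plus $O(\ln k)$ bounded smooth steps. Insert these steps one at a time. Each insertion composes the chart with a diffeomorphism that is affine in the angle outside $O(1)$ arcs of length at least $k^{-O(1)}$, and that has bounded derivatives on each of these arcs after rescaling.

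Spread each transition over arcs of successively doubled length. This writes the diffeomorphism as a product of $O(\ln k)$ diffeomorphisms, each supported on one arc and bounded there after rescaling. Each of them is Möbius-conjugate to a member of a fixed compact set. ∎

*Proof of Lemma 14.* Fix $L\ge L_0$. We show that an extent of at least $L$ occurs $O(k_s/L^3)$ times. Summing over $L=L_0,2L_0,4L_0,\dots$ then proves the lemma.

We keep for each descendant a compact convex set $Q$, such that the piece lies within distance $r$ of $Q$. Initially $Q$ is the convex hull of the segment $[-1,1]+iL^2/k_s$. Its perimeter is at most $4k_s/L^2$, and we may take $r=2\ln L+O_\delta(1)$ with $r\ge d_0$.

The maps $f^\pm$ do not increase distances, by the Schwarz–Pick lemma. So we may always give a child the convex hull of $f^\pm(Q)$, whose perimeter is at most that of $Q$. Let $N$ be the set of points within distance $2r$ of the line $\mathrm{Re}\,z=c$. If $Q$ misses $N$, there is only one child, and we do this.

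Otherwise, let $a,b\in\partial Q$ be points of $Q\cap N$ where $\ln|z-c|$ is largest and smallest, and let $\ell$ be the difference of these values. They divide $\partial Q$ into a left arc and a right arc. Let the lengths of these arcs be $x$ and $x'$. Both are at least $\ell$.

The map $f^+$ sends the semicircles centered at $c$ to vertical segments of Euclidean height $\pi/2k$. Let $a',b'$ be the tops of the segments through $f^+(a)$ and $f^+(b)$. Let $Q^+$ be the convex hull of $a'$, $b'$ and the image of the right arc.

Every point of $f^+(Q\cap N)$ lies vertically between that image and the geodesic $a'b'$, so it belongs to $Q^+$. The part of $Q$ to the right of $N$ is enclosed by the right arc and the chord $ab\subset Q\cap N$, so its image also belongs to $Q^+$. Hence the right child lies within distance $r$ of $Q^+$.

The perimeter of $Q^+$ is at most $x'+E$, where $E=O(r+\ln(2+\ell))$. Symmetrically, we obtain $Q^-$ of perimeter at most $x+E$.

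Give a set of perimeter $x$ the weight $w(x)=\max(0,\,x-\frac12\sqrt{Lx})$, which vanishes for $x\le L/4$. Assume that $x\le x'$.

If $x+E\le L/4$, use $Q^-$ for the left child and the hull of $f^+(Q)$ for the right child. The total weight does not increase.

Otherwise $x\ge L/5$, and we use $Q^-$ and $Q^+$. For large $L$,
$$w(x+E)+w(x'+E)\le w(x+x')+2E-\tfrac14\sqrt{Lx}\le w(x+x')-L/20 .$$

An extent of at least $L$ forces $\ell\ge L-O(r)$, so it falls under the second case. The initial weight is at most $4k_s/L^2$, which gives the claimed count. ∎

*Proof of Lemma 18.* We call $\vartheta(t)$ the *position* of time $t$, and measure distances between times by their positions. Let $N$ be large in terms of $\delta$, and let $\ell=\log^*m+O(1)$. Put $b=CN\lg(\ell/\delta)$ for a large constant $C$, and $R=20b(\ell+1)$. Let $W_j$ be the window of positions within $R-20bj$ of $u$.

At level $j$ we have a *chain*. This is a set of times with strictly monotone nonnegative integer labels, which meets every interval of length $b$ in $W_j$. At level $0$ the chain contains all times in $W_0$, labeled by themselves.

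The *height* of an element, other than the first, is the index of the highest bit in which its label differs from that of its predecessor. Between two equal heights there is a larger one, so every interval has a unique highest element.

We examine a sequence of candidates. A candidate with score $s\le b$ is accepted with probability $e^{(s-b)/N}$ if $s\ge b/2$, and is rejected otherwise. The marker is the position of the first accepted candidate.

*Elements.* We first examine the elements of the chain in order. The score of an element is the minimum of three quantities: $b$, its distance to the nearest higher element, and its distance to the boundary of $W_j$ minus $5b$.

*The valley.* If no element is accepted, then every element more than $6b$ inside $W_j$ has a higher element at distance less than $b$. For $x$ more than $8b$ inside $W_j$, let $\mathrm{top}(x)$ be the position of the highest element within $2b$ of $x$. Then $|\mathrm{top}(x)-x|\ge b$, and $\mathrm{top}$ is nondecreasing.

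So there is at most one point, the *valley*, at which $\mathrm{top}(x)$ passes from the left of $x$ to its right. The valley is the next candidate. Its score is the minimum of $b$ and its distance to the boundary of $W_j$ minus $10b$.

*The next chain.* If we still have not stopped, then $\mathrm{top}(x)$ is on the same side of $x$ for all $x$ more than $11b$ inside $W_j$. Say it is on the right. Scan the elements from the position $13b$ inside the left end of $W_j$, and keep those that are higher than all previously scanned ones. The kept elements in $W_{j+1}$, labeled by their heights, form the next chain.

Each kept element there has a higher element within $b$ on its right, so the gaps are less than $b$. Since $\mathrm{top}(x)\ge x+b$, moving the start of the scan by at most $b$ does not change the new chain.

The largest label drops to its logarithm at each level, while each chain has at least $20$ elements. So we stop within $\ell$ levels.

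*Stability.* Run the rule on two close inputs, using one shared uniform random variable for each candidate. As long as neither run has stopped, induction shows that their chains agree, except within $O(1)$ of the ends of the windows. Since $\mathrm{top}$ is monotone in both ends of the interval it inspects, their valleys are $O(1)$ apart, and they continue in the same direction. Corresponding scores therefore differ by $O(1)$, and corresponding positions differ by less than $100$. The positions are equal if the two functions $\vartheta$ are equal.

For two corresponding candidates with scores at least $b/2$, the acceptance probabilities differ by a factor of $1+O(1/N)$. So these candidates cause a first disagreement with total probability $O(1/N)$.

Elements with scores at least $b/3$ are at least $b/3$ apart, so there are $O(\ell^2)$ such candidates over all levels. Hence the candidates whose two scores lie on opposite sides of $b/2$ cause a disagreement with probability $O(\ell^2e^{-b/2N})$. The two probabilities add up to at most $\delta$. ∎
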